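\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
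\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Arithmeticity of Stokes groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Stokes automorphisms of an irregular singular differential equation generate a linear group, its Stokes group. We prove that an integral Stokes group is arithmetic, apart from simple factors which see only two opposite Stokes rays, in two general situations. The first is that of Stokes data of unitary type with arbitrary exponents, and includes all tame Morse functions. The second is that of semisimple connections with exponents in general position. If the Zariski closure is simple, integrality can be weakened to discreteness. We also prove arithmeticity for confluent hypergeometric equations with rational parameters and ramification at least three, outside an explicit set of exceptions. In particular, the Stokes group of the quantum differential equation of $\mathbb{P}^{n-1}$, $n\ge 3$, has finite index in $\SL_n(\Z)$ or in an integral symplectic group.
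\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The hypergeometric operators
\begin{equation}\label{eq:hyp}
\prod_{i=1}^n (z\partial_z-\alpha_i)-z\prod_{j=1}^m (z\partial_z-\beta_j)
\end{equation}
are the standard testing ground for questions about groups attached to differential equations. Their differential Galois groups were determined by F.~Beukers and G.~Heckman \cite{BH} for $n=m$, and by N.~Katz \cite{Katz} in the confluent case $n>m$.

For $n=m$ and cyclotomic parameters, the monodromy group consists of integer matrices. One can then ask whether it is \emph{arithmetic}, i.e.\ of finite index in the integer points of its Zariski closure, or \emph{thin} (see P.~Sarnak \cite{Sarnak}). Both cases occur. There are arithmetic families due to S.~Singh and T.~N.~Venkataramana \cite{SV}, and thin ones due to C.~Brav and H.~Thomas \cite{BT} and to E.~Fuchs, C.~Meiri and P.~Sarnak \cite{FMS}. Even in small rank, the question is being decided example by example (see \cite{RTTW}).

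At an irregular singular point, the monodromy is supplemented by the Stokes automorphisms. For \eqref{eq:hyp}, these were computed by A.~Duval and C.~Mitschi \cite{DM}, and used by Mitschi \cite{Mitschi} to recover Galois groups. M.~Hien \cite{Hien} computed the Stokes matrices by the topological method of \cite{DHMS}. For cyclotomic parameters, he found that they have rational entries, and integer entries if $n-m=1$. The group $\Gamma$ generated by the Stokes automorphisms, the \emph{Stokes group}, thus raises the same question as the monodromy group. We know of no earlier work on its arithmeticity in rank greater than two.

In this article, we show that the irregular question has a much more uniform answer than the regular one. We consider connections with exponential factors $\lambda\tau^\nu$, where $\lambda$ runs through a finite set $\Sigma\subset\C$. Each Stokes automorphism belongs to a ray spanned by a difference of two points of $\Sigma$. We call a simple factor of the Zariski closure of $\Gamma$ \emph{collinear} if the Stokes automorphisms with non-trivial image in this factor all belong to the two rays of one line. Such factors can be thin (Remark \ref{rem:thin}). Our main result gives two general settings in which they are the only source of thinness.

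\begin{theorem*}[=Theorem \ref{thm:main}]
Suppose that $\Gamma$ preserves a lattice and that one of the following holds:
\begin{enumerate}
\item[(a)] the connection is of unitary type (Definition \ref{def:unitary});
\item[(b)] the connection is semisimple, and no ray contains two distinct differences of points of $\Sigma$.
\end{enumerate}
Then the Zariski closure $\bH$ of $\Gamma$ is a semisimple $\Q$-group, and the image of $\Gamma$ in the product of the non-collinear $\Q$-simple factors of $\bH^{\mathrm{ad}}$ is arithmetic. If there is no collinear factor, then $\Gamma$ has finite index in $\bH(\Z)$.
\end{theorem*}

Condition (a) says that opposite Stokes automorphisms are inverse adjoints of each other. It puts no restriction on $\Sigma$, and it holds for the oscillatory integrals of every tame function with non-degenerate critical points. Condition (b) puts no restriction on the size or the shape of the Stokes multipliers. It covers the Fourier transform of any semisimple integral local system with singularities in general position. When the real Zariski closure is simple and not collinear, no lattice needs to be given: if $\Gamma$ is discrete, then it is an arithmetic lattice (Theorem \ref{thm:discrete}).

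The exponents of \eqref{eq:hyp} are the vertices of a regular $d$-gon, $d=n-m$, together with its centre if $m>0$. They usually violate (b), and the natural Hermitian form need not be definite. We treat this case separately.

\begin{theorem*}[=Theorem \ref{thm:hyp}]
Let the parameters be rational and let \eqref{eq:hyp} be irreducible and not Kummer induced, with $d\ge3$ and differential Galois group $G$. Assume that $G^{0,\mathrm{der}}$ is not $\SO_4$ or the image of $\SL_2^3$, and that the parameters are not exceptional (Definition \ref{def:exc}). Then the Stokes group is Zariski dense in $G^{0,\mathrm{der}}$, it preserves a lattice over a ring of cyclotomic integers, and it is arithmetic.
\end{theorem*}

Exceptional parameters exist only if $m>0$ and $d$ is divisible by $6$ or $8$. For the quantum differential equation of $\mathbb{P}^{n-1}$, $n\geq 3$, whose Stokes matrices were computed by D.~Guzzetti \cite{Guz}, we obtain a subgroup of finite index in $\SL_n(\Z)$ if $n$ is odd, and in an integral symplectic group if $n$ is even. For $n=5$, Laplace transform relates this equation to that of the mirror quintic, whose monodromy is thin \cite{BT}. The unramified equations of \cite{Hien} with cyclotomic parameters and $n\geq3$ are also arithmetic (Proposition \ref{prop:d1}).

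The last step of all our proofs is the theorem of Y.~Benoist and S.~Miquel \cite{BM} on groups containing a horospherical lattice. It extends work of H.~Oh \cite{Oh}, M.~S.~Raghunathan \cite{Rag92} and Venkataramana \cite{Ven}. The difficulty is to produce such a lattice. In the Galois group, the exponential torus splits the logarithm of a Stokes automorphism into weight vectors, as in \cite{Mitschi}. But this torus is not available inside $\Gamma$, and it need not even normalize the Zariski closure of $\Gamma$.

We replace it by another torus. Two opposite Stokes automorphisms normalize the unipotent group attached to either half-plane between them. Their Jacobson--Morozov element therefore splits all Stokes automorphisms off their line, and powers of the pieces lie in $\Gamma$. The pieces no longer belong to rays, but we can use them to construct a second cocharacter commuting with the first. This leads to an arithmeticity criterion which does not refer to differential equations (Theorem \ref{thm:crit}).

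Two of the ingredients have known models. The commutator argument in rank two (Proposition \ref{prop:hom}) is in the tradition of J.~Tits \cite{Tits}; compare the groups graded by root systems in \cite{EJK}. Enlarging a unipotent subgroup by the action of a Levi subgroup is a device of R.~Sarma and Venkataramana \cite{SaV}.

We do not decide the general case in which both (a) and (b) fail. For \eqref{eq:hyp}, we also leave open the excluded cases above, the case $d=2$, and the case $d=1$ with non-cyclotomic parameters.

\section{Stokes groups}

\subsection{Definition of the Stokes group}

Let $M$ be a germ of a meromorphic connection at $z=\infty$.

\begin{assumption}\label{ass:level}
After the ramification $z=\tau^d$, the exponential factors of $M$ are $\lambda\tau^\nu$, $\lambda\in\Sigma$, for an integer $\nu\ge1$ and a finite set $\Sigma\subset\C$.
\end{assumption}

The space of formal solutions is graded, $V=\bigoplus_{\lambda\in\Sigma}V_\lambda$. We give $\Hom(V_\lambda,V_\mu)$ the \emph{weight} $\mu-\lambda$, and call an endomorphism \emph{homogeneous} if it has a single weight. For $S\subset\C$, we write $\End(V)_S$ for the sum of the weight spaces with weights in $S$. Rays start at $0$ and do not contain it. Half-planes are open and bounded by a line through $0$.

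Let $\gamma$ be the formal monodromy, and let $\St_\theta$ be the Stokes automorphism in the direction $\theta=\arg\tau\in\R$. We use the following facts (see \cite[Chapters 8, 9 and 12]{PS}).
\begin{enumerate}
\item[(S1)] The logarithm $x_\theta:=\log\St_\theta$ lies in $\End(V)_{\rho_\theta}$ for the ray $\rho_\theta=-e^{-i\nu\theta}\R_{>0}$.
\item[(S2)] We have $\gamma^{-1}\St_\theta\gamma=\St_{\theta+2\pi/d}$. The topological monodromy is conjugate to the ordered product of $\gamma$ and the $\St_\theta$ in one period of length $2\pi/d$.
\item[(S3)] The data $(V,\gamma,(\St_\theta))$ classify $M$, and all such data occur. The differential Galois group $G$ is the Zariski closure of the group generated by $\gamma$, the $\St_\theta$ and the exponential torus $T$. The weight spaces of $T$ are those defined above.
\item[(S4)] The germ $M$ extends uniquely to a connection on $\Gm$ which is regular singular at $0$, and this extension has the same Galois group.
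\end{enumerate}

\begin{definition}
The \emph{Stokes group} of $M$ is the subgroup $\Gamma\subset\GL(V)$ generated by the $\St_\theta$, $\theta\in\R$.
\end{definition}

The group $\Gamma$ is normalized by $\gamma$. Its Zariski closure is connected, with Lie algebra generated by the $x_\theta$. We say that $\Gamma$ \emph{preserves a lattice} if $V=V_\Z\otimes\C$ for a $\Gamma$-stable free $\Z$-module $V_\Z$.

\begin{definition}\label{def:unitary}
The connection $M$ is of \emph{unitary type} if $V$ has a positive definite Hermitian form for which the $V_\lambda$ are orthogonal, and such that for every $\theta$ there is a $\theta'$ with $\St_\theta^*=\St_{\theta'}^{-1}$.
\end{definition}

\begin{lemma}\label{lem:galois}
If $M$ is semisimple, the homogeneous components of the $x_\theta$ generate the semisimple Lie algebra $[\fg,\fg]$, where $\fg=\operatorname{Lie}G$.
\end{lemma}

\begin{proof}
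The Lie algebra they generate belongs to the algebraic group $G_1$ generated by the $T$-conjugates of $\Gamma$. By (S3), $G_1$ is normal in $G$, and $G/G_1$ has abelian identity component, because a power of $\gamma$ commutes with $T$. As $G$ is reductive and $G_1$ is generated by unipotent elements, $G_1=G^{0,\mathrm{der}}$.
\end{proof}

\subsection{Integral structures}

\begin{lemma}\label{lem:lattice}
Let $K\subset\C$ be a number field and let $L$ be a local system on $\C\smallsetminus\Sigma$ with monodromy in $\GL_n(\mathcal O_K)$. Let $M$ be the germ at infinity of the Fourier transform of the regular holonomic module given by the middle extension of $L$. Then the Stokes group of $M$ preserves a graded $\mathcal O_K$-lattice in $V$.
\end{lemma}

\begin{proof}
Let $T_c$, $c\in\Sigma$, be the monodromy operators. The quiver of the middle extension consists of the spaces $\Phi_c=\operatorname{im}(1-T_c)$, the maps $u_c=1-T_c$ and the inclusions $v_c$ (see \cite[\S4.1]{Hien}). By \cite[\S5]{DHMS}, the two Stokes matrices act on $\bigoplus_c\Phi_c$. They are block triangular, with diagonal blocks $1$ or $1-u_cv_c=T_c|_{\Phi_c}$ and off-diagonal blocks $\pm u_cv_{c'}$. Hence the formal monodromy and the two unipotent Stokes matrices preserve the lattice $\bigoplus_c(1-T_c)\mathcal O_K^n$.

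Each unipotent Stokes matrix is the ordered product of the $\St_\theta$ whose rays lie in a half-plane. The first factor is obtained from this product by deleting the off-diagonal blocks whose weights are not on the first ray. By induction, all the factors preserve the lattice. By (S2), so does $\Gamma$.
\end{proof}

\section{Unipotent elements of discrete groups}

\subsection{Logarithms}

For a group $\Gamma$ of automorphisms of a finite dimensional real vector space, we put
\[
\Lambda:=\{x \text{ nilpotent}\mid \exp(Nx)\in\Gamma\text{ for some integer }N\ge1\}.
\]
This set lies in the Lie algebra of the Zariski closure of $\Gamma$.

\begin{lemma}\label{lem:malcev}
Let $\fn$ be a real Lie algebra consisting of nilpotent endomorphisms.
\begin{enumerate}
\item If a subset of $\Lambda$ generates a solvable real Lie algebra, then the $\Q$-Lie algebra it generates is contained in $\Lambda$. In particular, $\Lambda\cap\fn$ is a $\Q$-Lie algebra.
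\item If $x\in\Lambda$ normalizes $\fn$, then $\ad x$ preserves $\Lambda\cap\fn$.
\item If $\Gamma$ is discrete, then $\Lambda\cap\fn$ is a $\Q$-form of its real span $\fn'$, and $\Gamma\cap\exp\fn'$ is a lattice in $\exp\fn'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lie's theorem, a solvable Lie algebra generated by nilpotent endomorphisms consists of nilpotent endomorphisms. Now (1) and (3) are Mal'cev's theory of subgroups of unipotent groups \cite[Chapter II]{Rag72}. For (2), apply (1) to $\{x\}\cup(\Lambda\cap\fn)$.
\end{proof}

The rest of this section takes place in the following setting.

\begin{assumption}\label{ass:simple}
The field $\Bbbk$ is $\Q$ or $\R$. The group $\bH$ is a connected adjoint $\Bbbk$-simple group with $\Bbbk$-Lie algebra $\fh$, and $\Gamma\subset\bH(\R)$ is discrete. If $\Bbbk=\Q$, then $\Gamma$ is contained in an arithmetic subgroup of $\bH(\Q)$.
\end{assumption}

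In both cases $\Lambda\subset\fh$. Recall that a horospherical subgroup is the unipotent radical of a proper parabolic subgroup. A lattice in it is \emph{irreducible} if it meets every proper normal subgroup of the ambient group trivially.

\begin{theorem}[Benoist--Miquel \cite{BM}]\label{thm:BM}
Let $H$ be a semisimple real algebraic group of real rank at least two. A discrete Zariski dense subgroup of $H$ which contains an irreducible lattice of a non-trivial horospherical subgroup is a non-cocompact arithmetic lattice of $H$.
\end{theorem}

Under Assumption \ref{ass:simple}, irreducibility is automatic. For $\Bbbk=\Q$, this is because a non-trivial element of $\bH(\Q)$ has non-trivial image in every simple factor of $\bH(\R)$.

\subsection{Homogeneous generators}

\begin{proposition}\label{prop:hom}
Let $\fh=\bigoplus_{\omega\in\R^2}\fh_\omega$ be a grading over $\Bbbk$ whose weights do not lie on a line. If $\fh$ is generated by homogeneous elements of $\Lambda$, possibly of weight zero, then $\Gamma$ is an arithmetic lattice in $\bH(\R)$.
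\end{proposition}

\begin{proof}
For $\omega\ne0$, let $L_\omega$ be the $\Bbbk$-span of $\Lambda\cap\fh_\omega$. By Lemma \ref{lem:malcev} (2), the elements of $\Lambda\cap\fh_0$ normalize each $L_\omega$. Hence the $L_\omega$ generate a non-zero ideal, that is, they generate $\fh$.

If $\alpha$ and $\beta$ are linearly independent, they lie in a common half-plane, so that $[L_\alpha,L_\beta]\subset L_{\alpha+\beta}$. For $\omega\neq0$, put
\[
P_\omega:=\sum_{\substack{\alpha+\beta=\omega\\ \alpha,\beta\text{ independent}}}[L_\alpha,L_\beta]\ \subset L_\omega ,
\qquad\text{and put}\quad P_0:=\sum_{\omega\ne0}[L_{-\omega},P_\omega].
\]
We claim that $[L_\delta,P_\omega]\subset P_{\delta+\omega}$ for all $\delta\ne0$ and all $\omega$.

First let $\omega\ne0$. The claim holds by definition if $\delta$ and $\omega$ are independent, or if $\delta=-\omega$. If $\delta$ is proportional to $\omega$, then it is independent of each $\alpha$ and $\beta$ in the definition of $P_\omega$. The Jacobi identity gives
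\begin{equation}\label{eq:jacobi}
[L_\delta,[L_\alpha,L_\beta]]\subset[L_{\delta+\alpha},L_\beta]+[L_\alpha,L_{\delta+\beta}].
\end{equation}
If $\delta+\omega\ne0$, both pairs of weights on the right are independent, and the claim follows.

Now let $\omega=0$. Applying \eqref{eq:jacobi} to those summands of $P_0$ whose weights are proportional to $\delta$, we see that $P_0$ is contained in the sum of the $[L_{-\beta},L_\beta]$ with $\beta$ independent of $\delta$. For such $\beta$,
\[
[L_\delta,[L_{-\beta},L_\beta]]\subset[L_{\delta-\beta},L_\beta]+[L_{-\beta},L_{\delta+\beta}]\subset P_\delta .
\]
This proves the claim, and so $P:=\bigoplus_\omega P_\omega$ is an ideal.

If $P=0$, then the $L_\omega$ on different lines commute. Each line then generates an ideal, and at least two of these ideals are non-zero. This contradicts simplicity. Hence $P=\fh$, and $L_\omega=\fh_\omega$ for all $\omega\ne0$.

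For a general half-plane $\Pi$, the algebra $\bigoplus_{\omega\in\Pi}\fh_\omega$ is the nilradical of a proper parabolic subalgebra, and it is spanned by elements of $\Lambda$. By Lemma \ref{lem:malcev} (3), $\Gamma$ contains a lattice in the corresponding horospherical subgroup. The grading shows that the real rank is at least two, and $\Gamma$ is Zariski dense since $\Lambda$ generates $\fh$. Theorem \ref{thm:BM} applies.
\end{proof}

\subsection{Self-adjoint families}

We now fix a $\Bbbk$-linear anti-involution $*$ of $\fh$ such that $x\mapsto-x^*$ is a Cartan involution of $\fh_\R$.

\begin{definition}\label{def:family}
A \emph{self-adjoint family} for $\Gamma$ consists of sets $X_\rho\subset\fh$ of non-zero elements, indexed by the rays of $\R^2$ and empty for all but finitely many rays, and of subalgebras $\fn_\Pi\subset\fh$ of nilpotent elements, indexed by the half-planes, such that:
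\begin{enumerate}
\item the elements $x\in X_\rho$ generate $\fh$, and their exponentials generate $\Gamma$;
\item $\fn_\Pi$ contains $X_\rho$ for $\rho\subset\Pi$, and is normalized by $X_\rho$ for $\rho\subset\partial\Pi$;
\item $X_\rho^*=X_{-\rho}$.
\end{enumerate}
We call the elements of the $X_\rho$ \emph{generators}. A line is \emph{active} if it contains a ray $\rho$ with $X_\rho\neq\emptyset$.
\end{definition}

By (1) and (3), we have $\Lambda^*=\Lambda$.

\begin{lemma}\label{lem:levi}
Let $L_1,\dots,L_t$ be $\Q$-subspaces of $\Lambda$ which together generate $\fh$, each contained in a subalgebra of nilpotent elements. Let $Y=Y^*\subset\Lambda$ normalize each $L_i$. Then the $\Q$-Lie algebra $\fq$ generated by $Y$ is finite dimensional and semisimple. Moreover $\fq\otimes\R$ embeds into $\fh_\R$, and $-*$ is a Cartan involution of it.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:malcev} (3), each $L_i$ is a $\Q$-form of its real span. The algebra $\fq$ acts faithfully on $\bigoplus L_i$, because $\fh$ has trivial centre. So $\fq$ is finite dimensional, and $\fq\otimes\R$ acts faithfully on the sum of the real spans. This action factors through the map $\fq\otimes\R\to\fh_\R$, which is therefore injective. Its image is stable under a Cartan involution, hence reductive in $\fh_\R$. Being generated by nilpotent elements, it is semisimple.
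\end{proof}

\begin{theorem}\label{thm:crit}
Under Assumption \ref{ass:simple}, if $\Gamma$ has a self-adjoint family with at least two active lines, then $\Gamma$ is an arithmetic lattice in $\bH(\R)$.
\end{theorem}

\begin{proof}
In each case, we will construct a grading to which Proposition \ref{prop:hom} applies.

\medskip\noindent\emph{Step 1: the torus attached to a line.}
Let $\ell$ be an active line, with rays $\pm\rho$ and half-planes $\pm\Pi$. Put $L^\pm_\ell:=\Lambda\cap\fn_{\pm\Pi}$. These $\Q$-Lie algebras are normalized by the generators on $\ell$, and they contain all other generators. They therefore generate a non-zero ideal, hence all of $\fh$. By Lemma \ref{lem:levi}, the $\Q$-Lie algebra $\fq_\ell$ generated by $X_\rho\cup X_{-\rho}$ is semisimple.

The set $X_\rho$ generates an algebra of nilpotent elements. By \cite{BoT}, it lies in the nilradical of a minimal parabolic $\Q$-subalgebra $\fp\subset\fq_\ell$. Since $-*$ is a Cartan involution, $\fp^*$ is opposite to $\fp$. Thus $\fp\cap\fp^*$ is the centralizer of a maximal $\Q$-split toral subalgebra $\fa\subset\fq_\ell$. This subalgebra is $*$-stable and split, so $*$ is the identity on it.

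The $\fq_\ell$-modules $L_\ell^\pm$ are spanned over $\Q$ by weight vectors for $\fa$. Hence $\fh$ is generated by weight vectors which lie in $\Lambda$. If $\dim\fa\ge2$, two independent elements of $\fa$ give the required grading.

We may thus assume that $\dim\fa=1$ for every active line. Let $h_\ell\in\fa$ be the coroot of the largest positive root. It is the neutral element of an $\mathfrak{sl}_2$-triple in $\fq_\ell$, and $h_\ell^*=h_\ell$.

\medskip\noindent\emph{Step 2: elements of weight zero.}
Write $\fh_j$ for the eigenspaces of $\ad h_\ell$, and put $\Lambda_j:=\Lambda\cap\fh_j$. Suppose that there is a non-zero $y\in\Lambda_0$. Then $y^*\in\Lambda_0$ as well.

For $j\ne0$, Lemma \ref{lem:malcev} shows that $\Lambda_j$ is a $\Q$-vector space normalized by $\Lambda_0$. By Step 1, $\fh$ is generated by all the $\Lambda_j$. So those with $j\ne0$ generate a non-zero ideal, hence $\fh$. We apply Lemma \ref{lem:levi} to these spaces and to $Y=\{y,y^*\}$. By the Jacobson--Morozov theorem, the $\Q$-Lie algebra generated by $Y$ contains the neutral element $h'$ of an $\mathfrak{sl}_2$-triple with $[h',y]=2y$.

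The element $h'$ commutes with $h_\ell$. It is linearly independent of $h_\ell$, since $[h_\ell,y]=0$. It acts on each $\Lambda_j$, $j\ne0$, diagonalizably with integer eigenvalues. Hence $(h_\ell,h')$ gives the required grading.

We may thus assume:
\begin{equation}\label{eq:nozero}
\text{for every active line $\ell$, no non-zero element of $\Lambda$ commutes with $h_\ell$.}
\end{equation}

\medskip\noindent\emph{Step 3: consequences of \eqref{eq:nozero}.}
An $\mathfrak{sl}_2$-module without the weight zero has only odd weights. So the weights of $h_\ell$ on $L_\ell^\pm$ are odd. The bracket of two vectors of odd weight has even weight, and we conclude:
\begin{equation}\label{eq:abelian}
\text{$L_\ell^+$ and $L_\ell^-$ are abelian for every active line $\ell$.}
\end{equation}
By parity, an element of $\fq_\ell$ of weight $\pm1$ acts trivially on $L_\ell^\pm$, hence is zero. So $X_{\pm\rho}$ has weight $\pm2$.

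Let $a\in X_\rho$. By the graded Jacobson--Morozov theorem, $a$ belongs to an $\mathfrak{sl}_2$-triple in $\fq_\ell$ whose neutral element centralizes $\fa$. This element is $\Q$-split, so it lies in $\fa$, and it equals $h_\ell$. Consequently, $(\ad a)^i$ is injective on $\fh_j$ for $j\le-i$. Likewise, $(\ad a^*)^i$ is injective on $\fh_j$ for $j\ge i$.

Let $g$ be a generator on another active line $\ell'$. Both $a$ and $[g,a]$ lie in the same one of the algebras $L_{\ell'}^\pm$. By \eqref{eq:abelian}, $(\ad a)^2g=0$, and similarly $(\ad a^*)^2g=0$. As $g$ has only odd weights for $h_\ell$, we get
\begin{equation}\label{eq:pm}
g=g_++g_-,\qquad g_\pm\in\Lambda\cap\fh_{\pm1}.
\end{equation}

\medskip\noindent\emph{Step 4: at least three active lines.}
Choose a third active line $\ell''$. One of $a$, $a^*$ lies on the same side of $\ell''$ as $g$, and commutes with $g$ by \eqref{eq:abelian}. By the injectivity in Step 3, $g_-=0$ or $g_+=0$.

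Thus every generator is an eigenvector of every $h_\ell$. In particular, $[h_\ell,h_{\ell'}]$ commutes with all generators and is zero. Up to sign, the generators on $\ell$ and $\ell'$ have weights $(2,\pm1)$ and $(\pm1,2)$ for $(h_\ell,h_{\ell'})$. These weights are independent, so we have the required grading.

\medskip\noindent\emph{Step 5: exactly two active lines.}
We first show that $h_\ell$ and $h_{\ell'}$ commute. Let $w_1,w_2$ be products of operators $\ad g$, for generators $g$ on $\ell'$. Let $w_1^-,w_2^-$ be obtained by replacing each $g$ with $g_-$. By \eqref{eq:abelian}, $[w_1a,w_2a]=0$. Taking the component of lowest possible $h_\ell$-weight gives $[w_1^-a,w_2^-a]=0$.

So the elements $w^-a$ span an abelian algebra, normalized by the nilpotent algebra generated by the $g_-$. Hence $a$ and the $g_-$ generate a solvable Lie algebra. By Lemma \ref{lem:malcev} (1), we have $[[g_-,g'_-],a]\in\Lambda$ for all generators $g,g'$ on $\ell'$. This element has weight zero, so it vanishes by \eqref{eq:nozero}. Since $\ad a$ is injective on $\fh_{-2}$, we obtain the first of the relations
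\begin{equation}\label{eq:comm}
[g_-,g'_-]=0,\qquad [g_+,g'_+]=0 .
\end{equation}
The second follows by applying $*$.

Let $\rho'$ be the ray of $\ell'$ whose generators have $h_{\ell'}$-weight $2$, and let $b,c\in X_{\rho'}$. The elements $b_+$ and $c_-$ lie in the same one of the algebras $L_\ell^\pm$, so they commute. By \eqref{eq:comm}, $b_+$ also commutes with $(c_-)^*=(c^*)_+$. Taking adjoints, we see that the Lie algebra generated by all $b_+$ and $(b_+)^*$ commutes with the one generated by all $b_-$ and $(b_-)^*$.

Consider a Lie monomial in elements of $X_{\rho'}$ and their adjoints, of $h_{\ell'}$-weight $2j$. It is the sum of the corresponding monomials in these two algebras, and these have $h_\ell$-weights $j$ and $-j$. The element $h_{\ell'}\in\fq_{\ell'}$ is a linear combination of monomials with $j=0$. Hence $[h_\ell,h_{\ell'}]=0$.

It follows that the elements $g_\pm\in\Lambda$ of \eqref{eq:pm} are weight vectors for $(h_\ell,h_{\ell'})$, of weights $(\pm1,\pm2)$. By symmetry, the generators on $\ell$ are sums of elements of $\Lambda$ of weights $(\pm2,\pm1)$. Proposition \ref{prop:hom} applies once more.
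\end{proof}

\section{Arithmeticity of the Stokes group}

We pass from simple to semisimple groups by a standard form of Goursat's lemma.

\begin{lemma}\label{lem:goursat}
Let $\bH_1,\dots,\bH_t$ be adjoint $\Q$-simple groups which are $\Q$-isotropic and of real rank at least two. Let $\Gamma$ be a Zariski dense subgroup of $\prod\bH_i$ whose projections $\Gamma_i\subset\bH_i(\Q)$ are arithmetic. Then $\Gamma$ has finite index in $\prod\Gamma_i$.
\end{lemma}

\begin{proof}
By the normal subgroup theorem \cite{Mar}, each $\Gamma\cap\bH_i$ is trivial or of finite index in $\Gamma_i$.

Let $t=2$. If one of the two intersections has finite index, we are done. If both are trivial, $\Gamma$ is the graph of an isomorphism $\Gamma_1\simeq\Gamma_2$. This isomorphism is algebraic by superrigidity \cite{Mar}, contradicting Zariski density.

For general $t$, let $N_j$ be the kernel of $\Gamma\to\Gamma_j$. By the case $t=2$, the image of $N_j$ has finite index in $\Gamma_1$ for $j\ne1$. The iterated commutator of $N_2,\dots,N_t$ is contained in $\Gamma\cap\bH_1$ and is Zariski dense in $\bH_1$. So $\Gamma\cap\bH_1$ has finite index in $\Gamma_1$. The same holds for the other factors.
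\end{proof}

Recall that a simple factor of the Zariski closure of a Stokes group is \emph{collinear} if the rays $\rho_\theta$ for which $\St_\theta$ has non-trivial image in this factor lie on one line.

\begin{theorem}\label{thm:main}
Let $M$ satisfy Assumption \ref{ass:level}. Suppose that its Stokes group $\Gamma$ preserves a lattice and that one of the following holds:
\begin{enumerate}
\item[(a)] $M$ is of unitary type;
\item[(b)] $M$ is semisimple, and no ray contains two distinct elements of $\Sigma-\Sigma$.
\end{enumerate}
Then the Zariski closure $\bH$ of $\Gamma$ is a semisimple $\Q$-group, and the image of $\Gamma$ in the product of the non-collinear $\Q$-simple factors of $\bH^{\mathrm{ad}}$ is arithmetic. If there is no collinear factor, then $\Gamma$ has finite index in $\bH(\Z)$.
\end{theorem}

\begin{proof}
The $\Q$-Lie algebra $\fh$ of $\bH$ is generated by the $x_\theta$.

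In case (a), the adjoint permutes the elements $\pm x_\theta$. So it restricts to a $\Q$-linear anti-involution $*$ of $\fh$. Being self-adjoint and generated by nilpotent elements, $\fh$ is semisimple. The Cartan involution $-*$ preserves every ideal.

Fix a non-collinear $\Q$-simple factor. Let $X_\rho$ be the set of non-zero images in it of the $\pm x_\theta$ with $\rho_\theta=\rho$. Let $\fn_\Pi$ be the image of $\fh\cap\End(V)_\Pi$. Since the adjoint changes the sign of the weights, this is a self-adjoint family for the image of $\Gamma$. It has at least two active lines, so this image is arithmetic by Theorem \ref{thm:crit}.

In case (b), every $x_\theta$ is homogeneous by (S1). Hence $\fh$ is graded over $\Q$, and it is semisimple by Lemma \ref{lem:galois}. Every ideal of $\fh$ is graded, since it is stable under all derivations. Proposition \ref{prop:hom} applies to each non-collinear factor.

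In both cases, the proofs provide a grading of rank two over $\Q$ on each of these factors, and we conclude by Lemma \ref{lem:goursat}. The last assertion follows because arithmeticity is preserved by isogenies.
\end{proof}

\begin{theorem}\label{thm:discrete}
Let $M$ satisfy Assumption \ref{ass:level} and one of the conditions (a), (b). Suppose that $\Gamma$ is discrete, and that its real Zariski closure $H$ has simple Lie algebra and is not collinear. Then $\Gamma$ is a non-cocompact arithmetic lattice in $H$.
\end{theorem}

\begin{proof}
The centre of $H$ is finite, so the image of $\Gamma$ in the adjoint group is discrete. We argue as above with $\Bbbk=\R$.
\end{proof}

\section{Some special cases}

\subsection{Fourier transforms and Morse functions}

\begin{corollary}
The conclusion of Theorem \ref{thm:main} holds in the following cases.
\begin{enumerate}
\item $M$ is the Fourier transform of the middle extension of a semisimple local system on $\C\smallsetminus\Sigma$ with integral monodromy, and no ray contains two distinct elements of $\Sigma-\Sigma$.
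\item $M$ is the system of oscillatory integrals of a cohomologically tame function with non-degenerate critical points on a smooth affine variety. The critical values are arbitrary and may coincide.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the Fourier transform is semisimple and regular singular at $0$, and its exponents at infinity are given by $\Sigma$, up to sign. Its germ at infinity is semisimple by (S4). By Lemma \ref{lem:lattice}, we are in case (b).

In (2), the Lefschetz thimbles in a general direction form a basis of a lattice of solutions, and the Stokes automorphisms are the base changes between neighbouring directions. The thimbles in opposite directions are dual bases for the intersection pairing, up to a common sign \cite{Pham}. Thus $\St_\theta$ is an integer matrix with $\St_{\theta+\pi}={}^t\St_\theta^{-1}$, and we are in case (a).
\end{proof}

The relation $\St_{\theta+\pi}={}^t\St_\theta^{-1}$ also holds at the semisimple points of a Frobenius manifold \cite{Dub}. So case (a) applies there whenever the Stokes matrix is integral.

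\subsection{Collinear exponents}

\begin{remark}\label{rem:thin}
Collinear factors cannot be included in Theorem \ref{thm:main}. Take $\nu=d=1$, $\Sigma=\{1,\dots,n\}$, $\dim V_\lambda=1$ and $\gamma=1$. Let $x$ be a general integer matrix supported on the superdiagonal. Then $x$ and ${}^tx$ generate $\mathfrak{sl}_n$. For $N$ divisible by $n!$, the matrices $\exp(Nx)$ and $\exp(-N\,{}^tx)$ are integral Stokes data of unitary type. For large $N$ they play ping-pong on $\mathbb{P}^{n-1}$. So the Stokes group is free and Zariski dense in $\SL_n$, hence thin for $n\ge3$.
\end{remark}

The unramified hypergeometric equation has only two exponents. Here the formal monodromy supplies the horospherical lattice.

\begin{proposition}\label{prop:d1}
Let $m=n-1\ge2$, and let the parameters be generic and cyclotomic in the sense of \cite{Hien}. Then the Stokes group of \eqref{eq:hyp} has finite index in $\SL_n(\Z)$.
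\end{proposition}

\begin{proof}
By \cite[\S6.1]{Hien}, we can write $V=\C^{n-1}\oplus\C$ so that $\gamma=\operatorname{diag}(B,\pm1)$ with $B\in\GL_{n-1}(\Z)$, and the two unipotent Stokes matrices are given by an integer column $v$ and an integer row $w$. If $V'$ is the span of the $B^jv$, then $V'\oplus\C$ is a subobject of the Stokes data. By irreducibility, $V'=\C^{n-1}$. Dually, the rows $wB^j$ span the dual space. Hence $\Gamma$ contains lattices in two opposite horospherical subgroups of $\SL_n(\R)$, and Theorem \ref{thm:BM} applies.
\end{proof}

\section{The ramified confluent hypergeometric equation}

\subsection{The setting}

Let $M$ be the connection on $\Gm$ defined by \eqref{eq:hyp}. Let $G$ be its Galois group and put $\fs=[\fg,\fg]$. A non-zero constant in front of the first product would only rescale $z$.

\begin{assumption}\label{ass:hyp}
The parameters are rational, $\alpha_i-\beta_j\notin\Z$ for all $i,j$, and $d=n-m\ge3$. The connection $M$ is not Kummer induced. The group $G^{0,\mathrm{der}}$ is neither $\SO_4$ nor the image of $\SL_2^3$.
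\end{assumption}

We define numbers $c_j$ by
\begin{equation}\label{eq:cj}
\frac{\prod_{i=1}^n(1-e^{2\pi i\alpha_i}t)}{\prod_{j=1}^m(1-e^{2\pi i\beta_j}t)}=1+\sum_{j\ge1}c_jt^j .
\end{equation}

\begin{definition}\label{def:exc}
The parameters are \emph{exceptional} if all of the following hold:
\begin{enumerate}
\item $d$ is even and $m>0$;
\item $c_j=0$ for all $0<j<d/2$ with $j\not\equiv d/2\bmod2$;
\item the least $j\ge1$ with $c_j\ne0$ is $d/4$ or $d/6$.
\end{enumerate}
\end{definition}

We use the following results of Katz \cite[Chapter 3]{Katz}. The connection $M$ is irreducible and regular singular at $0$, and it is determined among irreducible connections on $\Gm$ by its formal types at $0$ and $\infty$. Put $\zeta=e^{2\pi i/d}$. After rescaling $\tau$, we have $\nu=1$ and
\[
V=V_0\oplus\bigoplus_{a\in\Z/d}\C e_a,\qquad\dim V_0=m,
\]
where $e_a$ has exponent $\zeta^a$. The formal monodromy maps $\C e_a$ to $\C e_{a+1}$, and has eigenvalues $e^{2\pi i\beta_j}$ on $V_0$. The monodromy $A$ at $0$ has eigenvalues $e^{2\pi i\alpha_i}$.

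By \cite[Theorem 3.6]{Katz}, $G^{0,\mathrm{der}}$ is $\SL_n$, $\SO_n$ or $\Sp_n$, unless $d=6$ and $n\in\{7,8,9\}$. In that case, the further possibilities are the images of $G_2$, $\mathrm{Spin}_7$, $\SL_3$, $\SL_2^3$, $\SL_2\times\Sp_4$, $\SL_2\times\SL_4$ and $\SL_3\times\SL_3$.

\begin{lemma}\label{lem:noncoll}
No simple ideal of $\fs$ has all its weights on one line.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:galois}, every simple ideal has a non-zero weight. The formal monodromy permutes these ideals and multiplies the weights by $\zeta$. An ideal with weights on a line therefore has at least $d/\gcd(d,2)$ conjugates. But by Katz's list and Assumption \ref{ass:hyp}, $\fs$ is simple, or else $d=6$ and $\fs$ has two simple ideals.
\end{proof}

\begin{lemma}\label{lem:hyplattice}
The Stokes group preserves a graded $\mathcal O_K$-lattice in $V$ for some cyclotomic field $K$.
\end{lemma}

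\begin{proof}
Adding the same rational number to all parameters does not change the Stokes group. So we may assume $d\alpha_i\notin\Z$ for all $i$. By \cite[Theorem 6.2.1]{Katz}, the pull-back of $M$ under $z=\tau^d$ is then the restriction to $\Gm$ of the Fourier transform of a middle extension. The underlying local system is a pull-back of a regular hypergeometric local system with rational parameters (see also \cite[\S7]{Hien}). By Levelt's theorem \cite[Theorem 3.5]{BH}, its monodromy lies in $\GL_n(\mathcal O_K)$ for a cyclotomic field $K$. We apply Lemma \ref{lem:lattice}.
\end{proof}

We fix any number field $K\subset\C$ and any graded $\mathcal O_K$-lattice preserved by $\Gamma$, and choose the $e_a$ in this lattice. Let $\Lambda\subset\End(V)$ be attached to $\Gamma$ as in Section 3. It is stable under conjugation by $\gamma$. For a ray $\rho$, let $\Lambda_\rho$ be the $\Q$-vector space $\Lambda\cap\End(V)_\rho$.

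\begin{lemma}\label{lem:dagger}
There is an antilinear anti-automorphism $\dagger$ of $\End(V)$ which preserves $\Lambda$ and maps $\Hom(V_\lambda,V_\mu)$ onto $\Hom(V_\mu,V_\lambda)$. If $d=2r$ and $y\in\Lambda$ has a non-zero entry $e_a\to e_b$, then it also has a non-zero entry $e_{b+r}\to e_{a+r}$.
\end{lemma}

\begin{proof}
Let $W$ be the conjugate dual of $V$, with $W_\lambda$ the conjugate dual of $V_\lambda$. For $g\in\GL(V)$, put $g^\sharp={}^t\bar g^{-1}\in\GL(W)$. Then $\gamma^\sharp$ and the automorphisms $\St'_\theta:=\St_{\theta+\pi}^\sharp$ are irreducible Stokes data on $W$, with the same exponents. Their topological monodromy is conjugate to $A^\sharp$.

The eigenvalues of $A$ and of $\gamma|_{V_0}$ have modulus one. So does the scalar by which $\gamma^d$ acts on the $e_a$, since $\det\gamma=\det A$. Hence the connection on $\Gm$ defined by the new data has the same formal types as $M$, and it is isomorphic to $M$. This gives a graded isomorphism $\varphi\colon V\to W$ of Stokes data.

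Put $y^\dagger=\varphi^{-1}\,{}^t\bar y\,\varphi$. Then $\St_{\theta+\pi}^\dagger=\St_\theta^{-1}$, which proves the first assertion. If $d=2r$, then (S2) shows that $g\mapsto((\gamma^{-r}g\gamma^r)^\dagger)^{-1}$ fixes $\Gamma$ pointwise. Hence $y=-(\gamma^{-r}y\gamma^r)^\dagger$ for all $y\in\Lambda$.
\end{proof}

\subsection{Chords}

We view a matrix entry $e_a\to e_b$ as a chord of the regular $d$-gon, and a block between some $e_a$ and $V_0$ as a radius. A \emph{chord element} is a non-zero element of some $\Lambda_\rho$ which involves no radius. Its chords are parallel, hence pairwise disjoint. For a chord element $y$, put
\[
h_y:=\sum_{a\to b}(E_{bb}-E_{aa}),
\]
where the sum runs over the chords occurring in $y$, and $E_{aa}$ is the projection onto $\C e_a$.

\begin{lemma}\label{lem:chord}
Let $y\in\Lambda_\rho$ be a chord element.
\begin{enumerate}
\item $\ad h_y$ preserves $\Lambda_{\rho'}$ for all rays $\rho'\ne\pm\rho$.
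\item The homogeneous components of $y$ lie in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $[y,y^\dagger]=\sum t_{ab}(E_{bb}-E_{aa})$ with $t_{ab}\in K^\times$. So the $\Q$-Lie algebra generated by $y$ and $y^\dagger$ contains $\sum f(t_{ab})(E_{bb}-E_{aa})$ for every $f\in t\Q[t]$. Since the $t_{ab}$ are non-zero algebraic numbers, we can choose $f$ with all $f(t_{ab})=1$. Hence this Lie algebra contains $h_y$. By Lemma \ref{lem:malcev} (2), $\ad h_y$ preserves $\Lambda\cap\End(V)_\Pi$ for the two half-planes bounded by $\pm\rho$. It also preserves the weights, and (1) follows.

(2) For $c\in\Z/d$, let $h_c=\gamma^ch_y\gamma^{-c}$. This is the element attached to a chord element on the ray $\zeta^c\rho$. The $h_c$ are commuting diagonal integer matrices. Those with $\zeta^c\ne\pm1$ preserve $\Lambda_\rho$ by (1). So the components of $y$ in their common eigenspaces lie in $\Lambda$.

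Each of these components has eigenvalue $2$ for $h_0$. If $d=2r$, then $h_r=-h_0$ by Lemma \ref{lem:dagger}. So the components are eigenvectors of all the $h_c$. Finally,
\[
\sum_{c\in\Z/d}\zeta^ch_c=\Big(\sum_{a\to b}\overline{(\zeta^b-\zeta^a)}\Big)\cdot\sum_{a\in\Z/d}\zeta^aE_{aa}.
\]
The first factor on the right is non-zero, since all its terms lie on one ray. The second factor is the operator defining the weights. Hence the components are homogeneous. Each homogeneous component of $y$ is a sum of some of them.
\end{proof}

\subsection{Radial directions}

In this subsection, let $d=2r$ and $m>0$. We call the rays $\zeta^a\R_{>0}$ \emph{radial}. Let $\xi_0$ be one of the $x_\theta$ on the ray $\R_{>0}$. The $x_\theta$ on radial rays are then the elements $\xi_a:=\gamma^a\xi_0\gamma^{-a}$, $a\in\Z$. The blocks which can occur in $\xi_a$ are
\begin{itemize}
\item the radii $e_{a+r}\to V_0$ and $V_0\to e_a$;
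\item the diameter $e_{a+r}\to e_a$;
\item the chords $e_{a+r-p}\to e_{a+p}$ with $0<|p|<r/2$.
\end{itemize}
Let $P$ be the set of those $p$ which do occur. By Lemma \ref{lem:dagger}, $P=-P$.

\begin{lemma}\label{lem:exists}
If the parameters are not exceptional, there is a homogeneous chord element which is not a diameter.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chord} (2), it suffices to find a chord element involving a chord which is not a diameter. A non-zero $x_\theta$ on a non-radial ray is such an element. So we assume that all of these vanish.

\medskip\noindent\emph{First case: $P=\emptyset$.}
Let $j\not\equiv0\bmod r$. The only possible entry of $\xi_j\xi_0$ is $e_r\to e_j$, and the only possible entry of $\xi_0\xi_j$ is $e_{j+r}\to e_0$. Both arise as products of two radii. They are distinct chords of weight $1+\zeta^j$, and they are not diameters. So we are done if $[\xi_j,\xi_0]\in\Lambda$ is non-zero for some such $j$.

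Otherwise all these products vanish. Then the homogeneous components of $\xi_i$ and $\xi_j$ commute whenever $i\not\equiv j\bmod r$. By Lemma \ref{lem:galois}, $\fs$ is a sum of ideals each of which has its weights on a line. This contradicts Lemma \ref{lem:noncoll}.

\medskip\noindent\emph{Second case: $P\ne\emptyset$.}
Put $p_0=\max P$ and $k=r-2p_0$. We first read off $k$ from \eqref{eq:cj}, using the monodromy identity as in \cite{Put}. By (S2), $A$ is conjugate to $\gamma\exp(\xi_0)$. The possible blocks of this matrix are
\[
e_a\to e_{a+1},\qquad e_{r-p}\to e_{p+1}\ \ (p\in P\cup\{0\}),\qquad e_r\to V_0,\quad V_0\to V_0,\quad V_0\to e_1 .
\]
Let $o=\lceil r/2\rceil$. If we delete $e_o$, the matrix becomes block triangular for the order $e_{o+1},\dots,e_{o+d-1}$, with $V_0$ placed just after $e_r$. Its only non-zero diagonal block is $\gamma|_{V_0}$. The Schur complement formula gives
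\[
\frac{\det(1-tA)}{\det(1-t\gamma|_{V_0})}=1-\sum_w a_wt^{|w|}.
\]
Here $w$ runs over the walks from $e_o$ to $e_o$ which avoid $e_o$ in between, $|w|$ is the length, and $a_w$ is the product of the blocks along $w$.

There is one such walk of length $r-2p$ for each $p\in P$, and all others have length at least $r$. Hence, for $0<j<r$, we have $c_j\ne0$ if and only if $j=r-2p$ with $p\in P$. Since the parameters are not exceptional, we get $k\ne r/2$ and $k\ne r/3$.

Now consider $y=[\xi_k,\xi_0]\in\Lambda$. A block of $\xi_0$ ending at $e_p$ can be followed by a block of $\xi_k$ starting at $e_{k+r-p'}$ only if $p+p'\equiv-2p_0\bmod d$. As $|p|,|p'|\le p_0<r/2$, this forces $p=p'=-p_0$. The product in the other order is similar. So the only possible entries of $y$ are
\[
e_{r+p_0}\to e_{k-p_0},\qquad e_{k+r-p_0}\to e_{p_0},\qquad e_r\to e_k,\qquad e_{k+r}\to e_0 ,
\]
where the last two pass through $V_0$. The first two have weight $2\cos(\pi p_0/r)(1+\zeta^k)$, and the last two have weight $1+\zeta^k$.

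The first entry is a product of two non-zero numbers. It differs from the second, and is not a diameter, because $k\ne r/2$. It differs from the last two because $k\ne r/3$. Hence $y$ is a chord element as required.
\end{proof}

\begin{lemma}\label{lem:radial}
If the parameters are not exceptional, the homogeneous components of $\xi_0$ lie in $\Lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:dagger}, the element of Lemma \ref{lem:exists} consists of two antipodal chords. Let their end points be $e_u$ and $e_{u+s}$, where $0<s<r$. Conjugating by $\gamma$, we obtain for every $u\in\Z/d$ a chord element on the ray of $\zeta^u+\zeta^{u+s}$. Its attached matrix is
\[
h(u)=E_{u,u}+E_{u+s,u+s}-E_{u+r,u+r}-E_{u+s+r,u+s+r}.
\]

The ray for $u=0$ is not real. So $\ad h(0)$ preserves $\Lambda_{\R_{>0}}$, by Lemma \ref{lem:chord} (1). Its eigenvalue is $1$ on the two radii of $\xi_0$, and $2$ on the diameter. On the chord with index $p$, it is $1$ only if $|p|=s$. Thus the component of $\xi_0$ for the eigenvalue $1$ lies in $\Lambda$, and it consists of the radii and possibly the chords $p=\pm s$.

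If these chords occur, then $s<r/2$, and the ray for $u=s$ is not real either. The eigenvalue of $\ad h(s)$ is $0$ on the radii. On the chords $p=\pm s$, it is $0$ only if $3s=r$. In that case these chords have weight $2\cos(\pi/3)=1$, like the radii.

In all cases, we obtain an element $\xi'\in\Lambda$ of weight $1$ such that $\xi_0-\xi'$ involves no radius. If this difference is not zero, we apply Lemma \ref{lem:chord} (2) to it.
\end{proof}

\subsection{The Stokes group}

\begin{theorem}\label{thm:hyp}
Let Assumption \ref{ass:hyp} hold, and suppose that the parameters are not exceptional. Then $\Gamma$ is Zariski dense in $G^{0,\mathrm{der}}$ and preserves a graded lattice over a ring of cyclotomic integers. For every graded $\mathcal O_K$-lattice preserved by $\Gamma$, the Zariski closure $\bH$ of $\Gamma$ in $\mathrm{Res}_{K/\Q}\GL_n$ is semisimple, and $\Gamma$ has finite index in $\bH(\Z)$.
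\end{theorem}

\begin{proof}
The lattice exists by Lemma \ref{lem:hyplattice}. We claim that the homogeneous components of every $x_\theta$ lie in $\Lambda$. If $x_\theta$ involves no radius, this is Lemma \ref{lem:chord} (2). If $d$ is odd, then no chord is parallel to a radius, and an $x_\theta$ involving a radius is already homogeneous. If $d$ is even, the remaining case is Lemma \ref{lem:radial}.

Hence the $\Q$-Lie algebra $\fh$ of $\bH$ is graded and generated by homogeneous elements of $\Lambda$. By Lemma \ref{lem:galois}, its $\C$-span in $\End(V)$ is $\fs$. This proves the density.

The algebra $\fh\otimes\C$ embeds into the product of the conjugates $\fs^\sigma$ under the embeddings $\sigma\colon K\to\C$, and it maps onto each of them. So $\fh$ is semisimple. Each $\Q$-simple ideal of $\fh$, after complexification, maps onto a non-zero ideal of some $\fs^\sigma$, compatibly with the weights. By Lemma \ref{lem:noncoll}, its weights do not lie on a line. We conclude by Proposition \ref{prop:hom} and Lemma \ref{lem:goursat}.
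\end{proof}

\begin{corollary}
For $n\ge3$, the Stokes group of the quantum differential operator $(z\partial_z)^n-z$ of $\mathbb{P}^{n-1}$ has finite index in $\SL_n(\Z)$ if $n$ is odd. If $n$ is even, it has finite index in the group of automorphisms of $\Z^n$ preserving a non-degenerate alternating form.
\end{corollary}

\begin{proof}
Here $m=0$, and the equation is not Kummer induced. The group $G^{0,\mathrm{der}}$ is $\SL_n$ for odd $n$ and $\Sp_n$ for even $n$ \cite{Katz87}. The Stokes matrices are integral \cite{Guz}, and so are their factors $\St_\theta$, as in Lemma \ref{lem:lattice}. We apply Theorem \ref{thm:hyp} with $K=\Q$.
\end{proof}

\end{document}
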